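\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[$C^*$-algebras of infinite symmetric groups]{\bf Infinite symmetric and
alternating groups are determined by their group $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $H$ be the finitary symmetric group or the alternating group on an infinite
set, and let $G$ be any discrete group. We prove that if $C^*_r(G)$ is
isomorphic, or only Morita equivalent, to $C^*_r(H)$, then $G\cong H$. Thus an
amenable group with infinite conjugacy classes can be $C^*$-superrigid, and it
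can even be simple and locally finite. When $H$ is countable, its unitary dual,
as a topological space, already determines $H$ among the countable groups
generated by elements of finite order.
\end{abstract}

\maketitle

\section{Introduction and Notations}

Groups in this paper are discrete and may have any cardinality, and
representations are unitary. We write $C^*_r(G)$ and $C^*(G)$ for the reduced
and the full $C^*$-algebra of a group $G$. They coincide when $G$ is amenable,
and for finite $G$ they are the complex group algebra $\C G$. A group $H$ is
\emph{$C^*$-superrigid} if $C^*_r(G)\cong C^*_r(H)$ implies $G\cong H$ for every
group $G$. In this language, Tong-Viet \cite{TV} proved that the finite
symmetric groups are $C^*$-superrigid.

Among infinite groups, $C^*$-superrigidity is known for torsion-free abelian
groups by Scheinberg \cite{Sch}, for finitely generated torsion-free nilpotent
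groups of class two by Eckhardt and Raum \cite{ER}, for free nilpotent groups by
Omland \cite{Om}, and for some torsion-free virtually abelian groups (see the
references in \cite{ACF}). Chifan and Ioana \cite{CI} obtained the first
non-amenable examples from the rigidity of group von Neumann algebras. In the
other direction, Curda, Hua and Slutsky \cite{CHS} have found torsion-free
groups that are not $C^*$-superrigid.

A non-trivial group is \emph{icc} if all its non-trivial conjugacy classes are
infinite. By Connes' theorem \cite{Con}, all countable amenable icc groups have
the same von Neumann algebra, so the method of \cite{CI} is not available for
them. Ariza Mej\'{\i}a, Chifan and Fern\'andez Quero \cite{ACF} record the open
problem of whether an amenable icc group can be $C^*$-superrigid. We show that
the most familiar amenable icc groups have a stronger property.

For a set $\Omega$, let $S_\Omega$ be the group of \emph{finitary} permutations
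of $\Omega$, that is, those moving finitely many points, and let $A_\Omega$ be
its subgroup of even permutations. Two unital $C^*$-algebras $A$ and $B$ are
\emph{Morita equivalent} if $B\cong pM_n(A)p$ for a projection $p$ that generates
$M_n(A)$ as an ideal. Isomorphic algebras are Morita equivalent.

\begin{theorem}\label{main}
Let $\Omega$ be an infinite set and let $H$ be $S_\Omega$ or $A_\Omega$. Let $G$
be a group. If $C^*_r(G)$ or $C^*(G)$ is Morita equivalent to $C^*_r(H)$, then
$G\cong H$. In particular, $H$ is $C^*$-superrigid.
\end{theorem}

Both groups are icc and locally finite, hence amenable, so the problem in
\cite{ACF} has an affirmative answer. We know of no earlier example of an
infinite $C^*$-superrigid group that is periodic, or that is amenable and
simple. The statement about Morita equivalence fails for finite symmetric groups
of degree at least $3$, since $\C S_n$ is Morita equivalent to the group algebra
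of any group with the same number of conjugacy classes. For the algebraic group
algebra we obtain the following.

\begin{corollary}\label{main1}
Let $H$ be $S_\N$ or $A_\N$, and let $G$ be a group. If $\C G$ and $\C H$ are
isomorphic $\C$-algebras, then $G\cong H$.
\end{corollary}

Let $\widehat G$ be the unitary dual of $G$, that is, the set of equivalence
classes of irreducible representations with the Fell topology. Under a mild
assumption on $G$, this space carries enough information.

\begin{theorem}\label{main2}
Let $H$ be $S_\N$ or $A_\N$, and let $G$ be a countable group generated by
elements of finite order. If $\widehat G$ is homeomorphic to $\widehat H$, then
$G\cong H$.
\end{theorem}

Our strategy is the one used for finite groups in \cite{TV}, which goes back to
Huppert \cite{Hupp}. There the smallest character degrees of $S_n$, together with
Clifford theory, force the unknown group to have an alternating chief factor at
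the top. A comparison of orders then shows that nothing lies below that factor.

For an infinite group neither degrees nor orders are available, and we replace
both. In place of the minimal degree $n-1$ we use representations in which every
group element differs from the identity by a compact operator. Rasala's results
on minimal degrees show that $H$ has exactly one such irreducible representation
of infinite dimension, and the group $C^*$-algebra detects this. So $G$ has
exactly one as well. We do not know in advance that $G$ is locally finite, but
the Kadison--Kaplansky theorem for amenable groups provides an element of finite
order in the image of this representation. Theorem \ref{th1}, an
infinite-dimensional relative of Jordan's theorem, then makes the representation
imprimitive, and it follows that $G$ maps onto an infinite alternating or
symmetric group. In place of the comparison of orders we use the ascending chain
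condition for ideals of $C^*(H)$, which shows that the kernel is trivial.

We use the following notation. Ideals of $C^*$-algebras are closed and
two-sided, and $\LL(B)$ is the lattice of ideals of $B$. The algebra of compact
operators on a Hilbert space $\HH$ is $\KK(\HH)$. The trivial representation of
$G$ is $1_G$, and its kernel in $C^*(G)$ is $J(G)$. The permutation
representation of $S_\Omega$ or $A_\Omega$ on $\ell^2(\Omega)$ is $\nu_\Omega$.
An operator $g$ is \emph{finitary} if $g-1$ has finite rank.

\section{Preliminaries}

We call a non-zero representation $\rho$ of a group $G$ \emph{small} if it has no
non-zero finite-dimensional subrepresentation and $\rho(g)-1$ is compact for all
$g\in G$. The second condition says that $\rho(J(G))$ consists of compact
operators.

A non-degenerate $C^*$-algebra of compact operators acts as a direct sum of
irreducible representations with finite multiplicities, and in each of these its
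image is the algebra of all compact operators \cite[Section 1.4]{Arv}. Hence
every small representation is a direct sum of irreducible small representations,
each occurring finitely often. If $\rho$ is irreducible and small on $\HH$, then
$\rho(C^*(G))=\KK(\HH)+\C1$.

\begin{lemma}\emph{(\cite[Result 3]{Ras}).}\label{lem1}
Let $n\geq 15$. The irreducible characters of $S_n$ of degree less than
$n(n-3)/2$ are those labelled by $(n)$, $(1^n)$, $(n-1,1)$ and $(2,1^{n-2})$.
\end{lemma}

An irreducible character of $A_n$ lies under an irreducible character of $S_n$ of
at most twice its degree. So for $n\geq15$, the only non-trivial irreducible
character of $A_n$ that can have degree less than $n(n-3)/4$ is the natural one,
of degree $n-1$.

\begin{lemma}\label{lem2}
Let $\Omega$ be infinite and let $H$ be $S_\Omega$ or $A_\Omega$. Then
$\nu_\Omega$ is irreducible and small, and every small representation of $H$ is a
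finite multiple of $\nu_\Omega$.
\end{lemma}

\begin{proof}
Write $\nu=\nu_\Omega$. Since $A_\Omega$ is $2$-transitive, the matrix of a
bounded operator commuting with $\nu(A_\Omega)$ is constant on the diagonal and
constant off the diagonal. The second constant is $0$, as the columns are square
summable. Thus $\nu$ is irreducible on $A_\Omega$. It is small because each
$\nu(h)$ is finitary.

Let $\rho$ be a small representation of $A_\Omega$ and let $c$ be a $3$-cycle.
The operator $\rho(c)-1$ is compact and normal with finite spectrum, so it has
finite rank $r$. This number does not depend on $c$, and $r>0$ because the
$3$-cycles generate $A_\Omega$.

Let $\Delta\subset\Omega$ have size $n$. The group $A_\Delta$ is generated by
$n-2$ three-cycles, so its space of fixed vectors has codimension at most
$r(n-2)$. For large $n$ we have $r(n-2)<n(n-3)/4$. By Lemma \ref{lem1}, the
irreducible constituents of $\rho$ on $A_\Delta$ are then exactly the trivial and
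the natural representation. The same is true of $\nu$. Therefore
$\|\rho(a)\|=\|\nu(a)\|$ for all $a\in\C A_\Omega$, and $\rho$ factors through
$\nu(C^*(A_\Omega))=\KK(\ell^2(\Omega))+\C1$. Every representation of this
algebra is the sum of a multiple of the identity representation and a
representation vanishing on the compact operators. The second summand consists of
fixed vectors, so it is zero. Hence $\rho$ is a multiple of $\nu$, and the
multiplicity is finite since $r$ is.

Now let $\rho$ be a small representation of $S_\Omega$. Its restriction to the
subgroup $A_\Omega$ of index $2$ is small, so we may write it as $\nu\otimes1$ on
$\ell^2(\Omega)\otimes\C^m$. For a transposition $t$, the operator
$\rho(t)(\nu(t)\otimes1)^{-1}$ commutes with $\rho(A_\Omega)$, so it equals
$1\otimes u$ for a matrix $u$. It differs from $1$ by a compact operator. Thus
$u=1$ and $\rho=\nu\otimes1$.
\end{proof}

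For $C^*$-algebras $B$ and $B'$, write $B\succeq B'$ if $\LL(B')\cong\LL(B/I)$
for some ideal $I$ of $B$, and $B\succ B'$ if $I$ can be taken non-zero. The
relation $\succeq$ is transitive, and a chain of such relations is strict as soon
as one of its links is. If $\LL(B)$ satisfies the ascending chain condition, then
$B\succ B$ is impossible. Indeed, an isomorphism $f$ from $\LL(B)$ onto the
lattice of ideals containing $I\neq0$ would give the strictly increasing chain
$0<f(0)<f^2(0)<\cdots$.

The next lemma takes the place of counting elements. Its first two parts are
essentially due to Formanek and Lawrence \cite{FL}.

\begin{lemma}\label{lem3}
Let $\Omega$ and $\Sigma$ be infinite sets, let $H\in\{S_\Omega,A_\Omega\}$ and
let $K\in\{S_\Sigma,A_\Sigma\}$.

$(i)$ The lattice $\LL(C^*(H))$ does not depend on $\Omega$, and it satisfies the
ascending chain condition.

$(ii)$ The maximal ideals of $C^*(H)$ are the kernels of the linear characters of
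$H$. There are two if $H=S_\Omega$ and one if $H=A_\Omega$.

$(iii)$ The relation $C^*(H)\succ C^*(K)$ does not hold.
\end{lemma}

\begin{proof}
$(i)$ Since $\C H$ is a directed union of finite-dimensional $C^*$-algebras, the
map $I\mapsto I\cap\C H$ is a bijection from $\LL(C^*(H))$ to the two-sided
ideals of $\C H$, and $I\cap\C H$ is dense in $I$ (see \cite{Bra}). Let $H_n$ be
$S_n$ or $A_n$, according to the type of $H$. Every bijection between finite
subsets of $\Omega$ is induced by an element of $A_\Omega$. So the ideals of
$\C H$ correspond to the sequences of $S_n$-invariant ideals
$U_n\subseteq\C H_n$ with $U_{n+1}\cap\C H_n=U_n$. This description does not
involve $\Omega$. For the rest of the proof we take $\Omega=\Sigma=\N$.

An ideal of $\C S_\N$ is determined by the set of partitions whose matrix blocks
it contains. By the branching rule, this set is closed under enlarging Young
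diagrams. Such sets satisfy the ascending chain condition \cite{FL}; this is also
a case of Higman's lemma on well-quasi-orders. Next let $t$ be a transposition.
On any finite subgroup of $A_\N$, conjugation by $t$ agrees with conjugation by
an element of $A_\N$. Thus every ideal $U$ of $\C A_\N$ is $t$-invariant, and
$U\mapsto U\oplus Ut$ is an order embedding into the ideals of $\C S_\N$. This
proves $(i)$.

$(ii)$ For $d\geq1$, let $I_d$ be the ideal of $C^*(S_\N)$ generated by
$\sum_{g\in S_{d+1}}\sgn(g)g$. By the branching rule, $I_d\cap\C S_n$ is the sum
of the blocks labelled by the partitions of $n$ with more than $d$ rows.

Suppose that $\sgn$ does not vanish on an ideal $I$. Then $I$ contains some
$a\in\C S_{d+1}$ with $\sgn(a)\neq0$, and multiplying $a$ by the generator of
$I_d$ gives $I_d\subseteq I$. In the same way, if the trivial character does not
vanish on $I$, then $I$ contains all blocks with more than $d$ columns, for some
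$d$. If both happen, then $I$ contains all of $\C S_n$ for large $n$, so
$1\in I$. This proves $(ii)$ for $S_\N$. If the trivial character does not vanish
on an ideal $U$ of $\C A_\N$, then neither linear character of $S_\N$ vanishes on
$U\oplus Ut$, and hence $1\in U$.

$(iii)$ Suppose that $\LL(C^*(K))\cong\LL(C^*(H)/I)$ with $I\neq0$. By $(i)$ we
have $H\neq K$. By $(ii)$ we cannot have $H=A_\N$ and $K=S_\N$. So $H=S_\N$ and
$K=A_\N$, and $C^*(H)/I$ has a single maximal ideal. After applying the
automorphism $g\mapsto\sgn(g)g$ of $C^*(H)$ if necessary, we may assume that
$\sgn$ does not vanish on $I$. Then $I_d\subseteq I$ for some $d$.

Put $B_d=C^*(S_\N)/I_d$. As $I_{d+1}$ is properly contained in $I_d$, we have
$B_{d+1}\succ B_d$. If $n>(d+1)^2$, then the conjugate of a partition of $n$ with
at most $d+1$ rows has more than $d+1$ rows. So the characters labelled by the
partitions with at most $d+1$ rows restrict to distinct irreducible characters of
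$A_n$. It follows that $\C A_n$ and $\C S_n$ have the same image in $B_{d+1}$,
and $B_{d+1}$ is a quotient of $C^*(A_\N)$. We obtain
$$B_d\succeq C^*(S_\N)/I\succeq C^*(A_\N)\succeq B_{d+1}\succ B_d,$$
which contradicts the ascending chain condition in $\LL(B_d)$.
\end{proof}

The following two lemmas are classical. The first comes from the proofs of
Jordan's theorem by Bieberbach and Frobenius, and the second is a form of weak
mixing. We include their short proofs.

\begin{lemma}\label{lem4}
Let $u$ and $v$ be unitary operators that generate a finite group. If
$\|u-1\|<1/2$ and $\|v-1\|<1/2$, then $uv=vu$.
\end{lemma}

\begin{proof}
Put $v_0=v$ and $v_{i+1}=uv_iu^{-1}v_i^{-1}$. Then
$\|v_{i+1}-1\|\leq2\|u-1\|\,\|v_i-1\|$. So $\|v_i-1\|<1/2$ for all $i$, and
$v_i=1$ for large $i$ because the group is finite.

Suppose that $v_{i+1}$ commutes with $u$. Then so does $u'=v_iuv_i^{-1}$. If
$u'\neq u$, these two operators have a common unit eigenvector $\xi$ with
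different eigenvalues. Then $\xi$ and $v_i^{-1}\xi$ lie in different eigenspaces
of $u$, and $\|v_i-1\|\geq\sqrt2$, which is false. Hence $v_i$ commutes with $u$.
The lemma follows by descending induction on $i$.
\end{proof}

\begin{lemma}\label{lem5}
Let $L$ be a group of unitary operators on $\HH$ with no non-zero
finite-dimensional invariant subspace. Let $a,b\in\KK(\HH)$ and $\delta>0$. Then
there is $k\in L$ with $\|a\cdot kbk^{-1}\|<\delta$ and
$\|kbk^{-1}\cdot a\|<\delta$.
\end{lemma}

\begin{proof}
By approximation, we may assume that $a=PaP$ and $b=PbP$ for a projection $P$ of
finite rank. Both norms are then at most $\|a\|\,\|b\|\,\|PkP\|$, and
$\|PkP\|^2\leq\operatorname{Tr}(kPk^{-1}P)$. Suppose that this trace is at least
$\gamma>0$ for all $k\in L$. In the space of Hilbert--Schmidt operators, let $Q$
be the element of least norm in the closed convex hull of
$\{kPk^{-1}\mid k\in L\}$. Then $Q$ is positive, compact and commutes with $L$,
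and $\operatorname{Tr}(QP)\geq\gamma$. An eigenspace of $Q$ for a non-zero
eigenvalue contradicts the hypothesis on $L$.
\end{proof}

We finish by listing the deeper results that we quote. Part $(a)$ of the next
lemma depends on the classification of finite simple groups.

\begin{lemma}\label{lem6}
$(a)$ \emph{(Hall \cite{Hall}).} An infinite simple periodic group of finitary
linear transformations of a vector space of characteristic $0$ is isomorphic to
$A_\Sigma$ for some infinite set $\Sigma$.

$(b)$ \emph{(Jordan, Wielandt; \cite[Theorem 3.3D]{DM}).} If $\Sigma$ is
infinite, then a primitive subgroup of $S_\Sigma$ is $A_\Sigma$ or $S_\Sigma$.

$(c)$ \emph{(\cite[Theorem 8.2A]{DM}).} If $\Sigma$ is infinite, then every
automorphism of $A_\Sigma$ is conjugation by a permutation of $\Sigma$, not
necessarily finitary.

$(d)$ \emph{(Tits \cite{Tits}).} An amenable subgroup of $GL_n(\C)$ has a
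solvable subgroup of finite index.
\end{lemma}

\begin{lemma}\label{lem7}
$(a)$ \emph{(Hulanicki, Lance; \cite[Theorem 2.6.8]{BO}).} For a group $G$, the
following are equivalent: $G$ is amenable; $C^*_r(G)$ is nuclear; the regular
representation weakly contains $1_G$; the canonical map $C^*(G)\to C^*_r(G)$ is
an isomorphism.

$(b)$ \emph{(Higson and Kasparov \cite{HK}; see \cite[Section 6.3]{Val}).} If $G$
is amenable and torsion-free, then the only projections in $C^*_r(G)$ are $0$ and
$1$.

$(c)$ \emph{(Rosenberg \cite{Ros}).} A separable $C^*$-algebra with exactly one
class of irreducible representations is isomorphic to $\KK(\HH)$ for some Hilbert
space $\HH$.
\end{lemma}

Part $(b)$ is the Kadison--Kaplansky conjecture for amenable groups. It is
usually stated for countable groups. The general case follows, since each element
of $C^*_r(G)$ lies in $C^*_r(G_0)$ for a countable subgroup $G_0$.

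\section{Proofs of the main results}

\begin{theorem}\label{th1}
Let $G$ be an irreducible group of unitary operators on an infinite-dimensional
Hilbert space $\HH$, with $g-1$ compact for all $g\in G$. Assume that $G$ is
amenable as a discrete group and is not torsion-free. Then $\HH$ is an orthogonal
sum of infinitely many non-zero finite-dimensional subspaces, which $G$ permutes
transitively by finitary permutations.
\end{theorem}

\begin{proof}
Suppose first that $G$ permutes the summands of an orthogonal decomposition
$\HH=\bigoplus_i\HH_i$ with at least two summands, all non-zero. It permutes them
transitively, being irreducible. If $g$ moves $\HH_i$, then
$\|(g-1)\xi\|=\sqrt2\,\|\xi\|$ for all $\xi\in\HH_i$. A compact operator sends an
orthonormal sequence to a sequence tending to $0$. So $g$ moves only finitely
many summands, and these are finite-dimensional. As every summand is moved by
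some element, the conclusion holds.

We therefore assume that there is no such decomposition, and derive a
contradiction. Steps $1$ and $4$ adapt familiar arguments, namely Clifford theory
for finitary groups (compare \cite{Phi}) and the proof of simplicity by
displacing supports.

{\bf Step $1.$} Every non-trivial normal subgroup $N$ of $G$ is irreducible.

The operators $x-1$, with $x\in N$, generate a non-zero $C^*$-algebra of compact
operators normalized by $G$. Its null space is $G$-invariant, hence zero. So
$\HH$ is a direct sum of irreducible representations of $N$ with finite
multiplicities. The group $G$ permutes the isotypic components, so there is only
one. Thus $\HH=\HH_0\otimes\C^m$, where $\HH_0$ is infinite-dimensional, and the
commutant of $N$ is $1\otimes M_m(\C)$. If $b$ lies in this commutant and
$g\in G$, then $gbg^{-1}-b$ lies in it too and is compact. Hence $gbg^{-1}=b$.
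Since $G$ is irreducible, $m=1$.

In particular, $G$ has no non-trivial abelian normal subgroup.

{\bf Step $2.$} The set $F$ of finitary elements of $G$ is a non-trivial locally
finite normal subgroup.

It is clearly a normal subgroup. It contains every element $g$ of finite order,
since $g-1$ is then compact and normal with finite spectrum. Thus $F\neq1$.

Let $X\leq F$ be finitely generated. It acts trivially on the orthogonal
complement of some finite-dimensional invariant subspace, so its norm closure
$\overline X$ is a compact Lie group. By Lemma \ref{lem6}$(d)$, the identity
component $\overline X^{\,\circ}$ is solvable, and so it is a torus. Hence
$T_X=X\cap\overline X^{\,\circ}$ is an abelian subgroup of finite index in $X$.
We have $T_X\leq T_Y$ whenever $X\leq Y$, and $gT_Xg^{-1}=T_{gXg^{-1}}$ for
$g\in G$. So the union of all the groups $T_X$ is an abelian normal subgroup of
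$G$. It is trivial by Step $1$, and therefore every $X$ is finite.

{\bf Step $3.$} If $x\in F$ and $\|x-1\|<1/2$, then $x=1$.

The set of all such $x$ is invariant under conjugation by $G$. By Step $2$ and
Lemma \ref{lem4}, it generates an abelian group. Now apply Step $1$.

{\bf Step $4.$} The group $S=[F,G]$ is simple and irreducible.

Let $L$ be any non-trivial normal subgroup of $G$, and let $x\in F$ and $g\in G$.
By Step $1$, Lemma \ref{lem5} applies to $L$. So there is $k\in L$ such that
$y=kgk^{-1}$ satisfies
$$\|xyx^{-1}y^{-1}-1\|=\|(x-1)(y-1)-(y-1)(x-1)\|<1/2.$$
The commutator on the left lies in $F$, so $x$ and $y$ commute by Step $3$. Put
$c=gy^{-1}=(gkg^{-1})k^{-1}$. Then
\begin{equation}\label{eq1}
c\in L\quad\text{and}\quad gxg^{-1}=cxc^{-1}.
\end{equation}
In particular, $gxg^{-1}x^{-1}=c\cdot xc^{-1}x^{-1}\in L$. This shows that $S$ is
contained in every non-trivial normal subgroup of $G$.

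Since $F$ is not abelian, $S\neq1$, and $S$ is irreducible by Step $1$. We have
$S\leq F$, so \eqref{eq1} with $L=S$ shows that every normal subgroup of $S$ is
normal in $G$. Hence $S$ is simple.

{\bf Step $5.$} The contradiction.

The group $S$ is periodic and finitary, and it is infinite because it is
irreducible on $\HH$. By Lemma \ref{lem6}$(a)$, $S\cong A_\Sigma$ for an infinite
set $\Sigma$. Its action on $\HH$ is irreducible and small. By Lemma \ref{lem2},
we may identify $\HH$ with $\ell^2(\Sigma)$ so that $S=\nu_\Sigma(A_\Sigma)$.

Let $g\in G$. By Lemma \ref{lem6}$(c)$, some permutation operator $u$ on
$\ell^2(\Sigma)$ induces the same automorphism of $S$ as $g$ does. By Schur's
lemma, $g$ is a scalar multiple of $u$. So $G$ permutes the coordinate lines of
$\ell^2(\Sigma)$, contrary to our assumption.
\end{proof}

\begin{rem}
Amenability cannot be dropped from Theorem \ref{th1}, as the group of all unitary
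operators in $1+\KK(\HH)$ shows. We do not know whether the assumption on torsion
is needed. If it is not, then the proof below gives Theorem \ref{main2} for all
countable groups $G$.
\end{rem}

\begin{theorem}\label{th2}
Let $\Omega$ be infinite and let $H$ be $S_\Omega$ or $A_\Omega$. Let $G$ be an
amenable group such that

$(1)$ $G$ has exactly one irreducible small representation, up to equivalence;

$(2)$ no non-trivial quotient of $G$ is torsion-free;

$(3)$ $\LL(C^*(G))\cong\LL(C^*(H))$.

\noindent Then there is an infinite set $\Sigma$ such that $G\cong S_\Sigma$ if
$H=S_\Omega$, and $G\cong A_\Sigma$ if $H=A_\Omega$.
\end{theorem}

\begin{proof}
Let $\rho$ be the representation in $(1)$. Every small representation of $G$ is
then a finite multiple of $\rho$. The group $\rho(G)$ is amenable, and by $(2)$
it is not torsion-free. So Theorem \ref{th1} provides a transitive action of $G$
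by finitary permutations on an infinite set.

For any such action, on a set $\Sigma$ say, the representation of $G$ on
$\ell^2(\Sigma)$ is small. Indeed, each element acts by a finitary operator.
Also, the projection onto a finite-dimensional invariant subspace has constant
diagonal and finite trace, so it is zero. Choose the action so that the
multiplicity of $\rho$ in $\ell^2(\Sigma)$ is as small as possible.

We claim that this action is primitive. Otherwise $G$ preserves a partition
$\Sigma'$ of $\Sigma$ into at least two blocks, each with at least two points.
Each block is moved by some element of $G$, and lies in the support of that
element, so it is finite. Hence $\Sigma'$ is infinite, and $G$ acts on it
transitively by finitary permutations. The functions that are constant on blocks
form a proper subrepresentation of $\ell^2(\Sigma)$ equivalent to
$\ell^2(\Sigma')$. This contradicts the choice of $\Sigma$.

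Let $M$ be the kernel of the action. By Lemma \ref{lem6}$(b)$, the group $K=G/M$
is $A_\Sigma$ or $S_\Sigma$. Suppose that $M\neq1$. Then the canonical surjection
$C^*(G)\to C^*(K)$ has non-zero kernel, and $(3)$ gives $C^*(H)\succ C^*(K)$.
This is impossible by Lemma \ref{lem3}$(iii)$. Thus $G\cong K$. Finally, $C^*(K)$
and $C^*(H)$ have the same number of maximal ideals by $(3)$, so $K$ and $H$ are
of the same type by Lemma \ref{lem3}$(ii)$.
\end{proof}

{\bf Proof of Theorem \ref{main}.} Put $A=C^*(H)=C^*_r(H)$. Let $B$ be whichever
of $C^*_r(G)$ and $C^*(G)$ is Morita equivalent to $A$, and write $B=pM_n(A)p$ as
in the definition.

The algebra $A$ is the closure of a directed union of finite-dimensional
$C^*$-algebras. Hence it is nuclear, and it has real rank zero, which means that
its self-adjoint elements are limits of self-adjoint elements with finite
spectrum. Both properties pass to matrix algebras, corners and quotients (see
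\cite{BO,BP}). Thus $C^*_r(G)$ is nuclear. By Lemma \ref{lem7}$(a)$, $G$ is
amenable and $B=C^*(G)$. We check the three conditions of Theorem \ref{th2}.

Let $Q$ be a non-trivial quotient of $G$. Then $C^*_r(Q)$ is a quotient of $B$,
so it has real rank zero. It is not one-dimensional, and therefore it contains a
projection other than $0$ and $1$. By Lemma \ref{lem7}$(b)$, $Q$ is not
torsion-free. This is $(2)$.

We now use the standard correspondences given by a Morita equivalence
\cite[Section 3.3]{RW}. The map $I\mapsto pM_n(I)p$ is an isomorphism from
$\LL(A)$ to $\LL(B)$, which is $(3)$. A representation $\pi$ of $A$ on $\HH$
gives a representation $\pi^p$ of $B$ on the range of $p$ in $\HH^n$. This is an
equivalence of categories, and it respects kernels. Since $pM_n(I)p$ generates
$M_n(I)$ as an ideal of $M_n(A)$, the algebra $\pi(I)$ consists of compact
operators if and only if $\pi^p(pM_n(I)p)$ does. Taking $I=A$, we see that $\pi$
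is finite-dimensional if and only if $\pi^p$ is.

The ideal $J(G)$ is maximal in $B$. By Lemma \ref{lem3}$(ii)$, it corresponds to
the kernel of a linear character of $H$. After applying the automorphism
$h\mapsto\sgn(h)h$ of $A$ if necessary, we may assume that $J(G)$ corresponds to
$J(H)$. Then $\pi$ is a small representation of $H$ if and only if $\pi^p$ is a
small representation of $G$. So $(1)$ follows from Lemma \ref{lem2}.

By Theorem \ref{th2}, $G$ is $S_\Sigma$ or $A_\Sigma$, of the same type as $H$,
for an infinite set $\Sigma$. The least cardinality of a dense subset of the
$C^*$-algebra of an infinite group is the cardinality of the group. This cardinal
is the same for $A$ and $B$, since each of them is a corner of a matrix algebra
over the other. Hence $|\Sigma|=|G|=|H|=|\Omega|$ and $G\cong H$.
$\hfill\square$

\medskip

{\bf Proof of Corollary \ref{main1}.} The algebra $\C H$ has countable dimension,
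and its finitely generated subalgebras are finite-dimensional. The same is then
true of $\C G$, so $G$ is countable and locally finite. Thus $C^*(G)$ and
$C^*(H)$ are AF algebras. Their ordered $K_0$-groups, with order units, are those
of the algebras $\C G$ and $\C H$, and so they are isomorphic. By Elliott's
theorem \cite{Ell}, this invariant classifies unital AF algebras. Hence
$C^*(G)\cong C^*(H)$, and Theorem \ref{main} applies. $\hfill\square$

\medskip

{\bf Proof of Theorem \ref{main2}.} Again we verify the hypotheses of Theorem
\ref{th2}. Condition $(2)$ holds because $G$ is generated by elements of finite
order. Condition $(3)$ holds because $\LL(C^*(G))$ is isomorphic to the lattice
of open subsets of $\widehat G$, and similarly for $H$.

By Lemma \ref{lem3}$(ii)$, every non-empty closed subset of $\widehat H$ contains
a linear character, and the linear characters are the only closed points. So the
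closed subset of $\widehat G$ consisting of the representations weakly contained
in the regular representation $\lambda$ has a closed point $\pi$. The unital
separable algebra $\pi(C^*(G))$ has only one class of irreducible
representations, so $\pi$ is finite-dimensional by Lemma \ref{lem7}$(c)$. Now
$1_G$ is contained in $\pi\otimes\overline\pi$. The latter is weakly contained in
$\lambda\otimes\overline\pi$, which is a multiple of $\lambda$. Therefore $G$ is
amenable.

The closed point $1_G$ corresponds to a linear character of $H$. Tensoring with
$\sgn$ is a homeomorphism of $\widehat H$, so we may assume that $1_G$
corresponds to $1_H$.

We claim that an irreducible representation $\rho\neq1_X$ of a countable group
$X$ is small if and only if its closure in $\widehat X$ is $\{\rho,1_X\}$. If
$\rho$ is small, then $\rho(C^*(X))=\KK(\HH)+\C1$, and the closure is as stated.
Conversely, assume that the closure is $\{\rho,1_X\}$. Then $\rho$ is not a
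closed point, so it is infinite-dimensional. Moreover, the separable algebra
$\rho(J(X))$ has exactly one class of irreducible representations. By Lemma
\ref{lem7}$(c)$ it is isomorphic to an algebra $\KK(\HH')$. As it acts
irreducibly, it consists of compact operators. This proves the claim.

It follows that the homeomorphism matches the irreducible small representations
of $G$ with those of $H$, and Lemma \ref{lem2} gives $(1)$. By Theorem \ref{th2},
$G$ is a finitary symmetric or alternating group of the same type as $H$ on an
infinite set. That set is countable since $G$ is, and so $G\cong H$.
$\hfill\square$

\end{document}
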